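# Density and ergodicity of solutions of random algebraic differential equations of higher order

Claude

*Autonomous unpublished manuscript*

**Abstract.** An algebraic differential equation $y^{(n)}=P/Q$ of order $n\ge2$ defines a holomorphic foliation tangent to the Cartan distribution of a compactified jet space. We choose the equation at random among those of degree $N$. Our main result is that, outside an event whose probability decays faster than any power of $N$, every leaf is dense and the foliation is ergodic. The branches of any one solution then approximate all initial data over every point. The same theorem holds for Legendrian foliations of any projective contact threefold.

## Introduction

This paper concerns the global behavior, in the complex domain, of the solutions of a typical equation

$$Q(x,y,\dots,y^{(n-1)})\,y^{(n)}=P(x,y,\dots,y^{(n-1)}),\tag{1}$$

where $P,Q$ are polynomials. For $n=1$, the classical theorem of Khudai-Verenov says that a generic polynomial foliation of $\mathbb C^2$ has dense leaves (see [IY, §28]). We ask for the corresponding statement when $n\ge 2$.

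Equation (1) is a vector field tangent to a fixed non-integrable plane field $E$ on the space of $(n-1)$-jets. We compactify this space to a *jet manifold* $(X,E)$, defined in §1.1, and fix a positive line bundle $L\to X$. An equation of degree $N$ is then a section $s\in H^0(X,E\otimes L^N)$. It defines a foliation $\mathcal F_s$ of $X\setminus\{s=0\}$. The space of sections carries a natural Gaussian measure $\mu_N$ (§1.2). Our result is the following.

**MAIN THEOREM.** *Let $(X,E)$ be a jet manifold of order $n\ge2$, and let $(L,h)$ be a positive Hermitian line bundle on $X$. There are open sets $\mathcal O_N\subset H^0(X,E\otimes L^N)$, with $\mu_N(\mathcal O_N)\ge1-C_kN^{-k}$ for every $k$, such that for all $s\in\mathcal O_N$:*

1. *every leaf of $\mathcal F_s$ is dense in $X$;*
2. *$\mathcal F_s$ is ergodic, i.e., every measurable union of leaves is Lebesgue null or conull.*

For the Semple tower over $\mathbb{CP}^2$, we can return to the language of equations.

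**COROLLARY.** *Let (1) be the equation defined by $s\in\mathcal O_N$, and let $y$ be any germ of a holomorphic solution along which $Q\not\equiv0$. For every $x_1\in\mathbb C$, the vectors $(\tilde y(x_1),\dots,\tilde y^{(n-1)}(x_1))$, where $\tilde y$ ranges over the analytic continuations of $y$ to $x_1$, are dense in $\mathbb C^n$.*

In particular, no such solution is finitely valued or satisfies an algebraic equation of lower order.

For unconstrained vector fields, open sets of foliations with dense leaves were constructed by Müller [Mu] on $\mathbb{CP}^2$ and by Loray and Rebelo [LR] on all projective spaces. Density can also fail on an open set, as Alvarez and Deroin [AD] showed in degree two. The constructions of [Mu, LR] do not keep the foliation tangent to $E$. Moreover, our sections have singular sets of positive dimension $n-1$.

The generic results known to us in higher order are algebraic. Falla Luza [FL] proved that generic second-order equations on $\mathbb{CP}^2$ have no algebraic solutions. DeVilbiss and Freitag [DF] and Jaoui [Ja] proved strong minimality for generic equations and generic vector fields, respectively. Such results concern Zariski closures of solutions. For $n\ge2$, we know of no earlier result that gives Euclidean density even on a set of positive measure in $H^0(X,E\otimes L^N)$. Our theorem is asymptotic in $N$, and we do not claim full measure in any fixed degree.

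A few informal remarks may help to orient the reader. After dilation by $\sqrt N$, a random section has a universal Gaussian limit, as in the work of Bleher, Shiffman and Zelditch [BSZ1, BSZ2]. But the dilation also flattens $E$. The limit leaves lie in parallel planes, so the limit foliation has $n-1$ first integrals. The actual leaves drift across these planes at the rates $N^{-1/2},\dots,N^{-(n-1)/2}$.

We first control this drift by a penalized maximum principle, which lets us steer a leaf in any direction of $E$ (§2). We then build loops whose holonomy turns the drift into a contraction, at all $n-1$ rates simultaneously (§3). Finally, we show that every leaf reaches such a system of loops (§§4–5).

Several tools are borrowed. The maximum principle on leaf closures is familiar from [CLS]. Covering families of contractions come from the theory of blenders [BD, HN]. The barrier method of [NS, GW] produces prescribed local configurations with positive probability, and the ergodicity argument uses an inequality of Lasota–Yorke type [LY].

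## 1. Notation

### 1.1. Jet manifolds

A *jet manifold of order $n$* is a connected projective manifold $X$ of dimension $n+1$, with a holomorphic subbundle $E\subset TX$ of rank two, such that:

- the local sections of $E$ and their iterated brackets span $TX$ at every point;
- near some point $p_0$ there are coordinates $(x,y_0,\dots,y_{n-1})$ in which $E$ is spanned by

$$A=\partial_x+y_1\partial_{y_0}+\dots+y_{n-1}\partial_{y_{n-2}},\qquad B=\partial_{y_{n-1}}.$$

Every projective contact threefold is a jet manifold of order two, by Darboux's theorem.

The main example is the Semple tower (see [De1]). Start with a projective surface $X_0$ and $E_0=TX_0$. Let $\pi:X_{j+1}\to X_j$ be the bundle of lines in $E_j$, and let $E_{j+1}$ be the preimage under $d\pi$ of the tautological line. The first brackets of $E_{j+1}$ span $d\pi^{-1}(E_j)$, so $(X_{n-1},E_{n-1})$ is a jet manifold of order $n$.

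When $X_0=\mathbb{CP}^2$, the coordinates above identify a Zariski open set with $\mathbb C^{n+1}$. There a section of $E\otimes L^N$ has the form $QA+PB$ with $P,Q$ polynomials, and it represents equation (1).

### 1.2. Random sections and their foliations

Write $\|e_L\|_h^2=e^{-\varphi}$ for a local frame $e_L$. We give $X$ and $E$ the metric $\omega=\frac i2\partial\bar\partial\varphi$. Then $\mathcal H_N=H^0(X,E\otimes L^N)$ has an $L^2$ inner product, and $\mu_N$ is its standard complex Gaussian measure.

For $s\neq0$, the leaves of $\mathcal F_s$ are the integral curves of $s$ in the connected manifold $X_s=X\setminus\{s=0\}$. The closure $M$ of a leaf is invariant under the local flows of $s$, and $M\cap X_s$ is dense in $M$.

Constants $C$ are independent of $N$, of the section, and of the base points of our charts.

## 2. Scaling

Put

$$\rho=N^{1/40},\qquad T=\rho^5,\qquad \varepsilon=N^{-1/2}=\rho^{-20}.$$

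About each $q\in X$ choose holomorphic coordinates $\zeta=(z,c)\in\mathbb C^2\times\mathbb C^{n-1}$, orthonormal at $q$, with $E_q=\{c=0\}$. Choose a frame with $\varphi=|\zeta|^2+O(|\zeta|^3)$. We make these choices with uniform bounds, and continuously in $q$ near $p_0$. Let $Z_1,Z_2$ be the frame of $E$ dual to $dz_1,dz_2$, and write

$$s=(N/\pi)^{(n+1)/2}\,(V_1Z_1+V_2Z_2)\otimes e_L^N .$$

From now on $\zeta$ denotes the coordinates *dilated by $\sqrt N$*. On the ball $|\zeta|\le6T$ we have

$$N\varphi=|\zeta|^2+O(\rho^{-5}),\qquad E=\{dc=\Gamma(\zeta)\,dz\},\qquad|\Gamma|\le C\rho^{-15},\tag{2}$$

with $\Gamma$ holomorphic. The foliation is generated by $(V,\Gamma V)$, where $V=(V_1,V_2)$.

We identify $\nu\in\mathbb C^2$ with $(\nu,0)$, and put

$$V_\nu(\zeta)=V(\nu+\zeta)\,e^{-\langle z,\nu\rangle-|\nu|^2/2}.$$

This operation translates the function $|V|e^{-|\zeta|^2/2}$ and the foliation. Also, $(V_o)_\nu$ equals $V_{o+\nu}$ up to a unimodular constant. A *site* is a point of $\frac14\mathbb Z^4\subset\mathbb C^2$. Every point of $\mathbb C^2$ is within $\frac14$ of a site.

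### 2.1. Scaling limit of the random section

Let $\mathfrak F$ be the space of entire maps $F:\mathbb C^{n+1}\to\mathbb C^2$ with $\|F\|^2=\pi^{-n-1}\int|F|^2e^{-|\zeta|^2}<\infty$. Its Gaussian field is

$$G(\zeta)=\sum_\alpha \xi_\alpha\,\zeta^\alpha/\sqrt{\alpha!},$$

where the $\xi_\alpha$ are independent standard complex Gaussian vectors in $\mathbb C^2$. Each $G_\nu$ has the same law as $G$.

The following lemma is a vector-valued form of the universal scaling limit of [BSZ1] (see also [BSZ2, Lemma 2.1]). We include a proof by peak sections, as in [Ti].

**LEMMA 2.1.** (a) *For $|\zeta|\le4T$, the quantity $|V(\zeta)|e^{-|\zeta|^2/2}$ is at most $C$ times the $L^2$ norm of $s$ on the dilated unit ball about $\zeta$.*

(b) *If $N\to\infty$, the points $q_N\in X$ are arbitrary and $|\nu_N|\le3T$, then $V_{\nu_N}$ converges in law to $G$ for the topology of locally uniform convergence.*

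*Proof.* Part (a) follows from (2) and the submean inequality.

For (b), let $S_Ns=V_{\nu_N}$. If $\|s_N\|\le1$, then (a) and Fatou's lemma show that $S_Ns_N$ subconverges to some $F$ with $\|F\|\le1$.

Conversely, let $F$ be a polynomial. Multiply it by a cutoff that equals $1$ on $|\zeta|\le r$, vanishes on $|\zeta|\ge2r$, and has gradient $O(1/r)$. The result represents a smooth section of $E\otimes L^N$, whose $\bar\partial$ has norm at most $C\sqrt N\|F\|/r$. For large $N$, Hörmander's estimate [De2, Ch. VIII] solves $\bar\partial u=f$, for $\bar\partial$-closed $(0,1)$-forms $f$ with values in $E\otimes L^N$, with $\|u\|\le CN^{-1/2}\|f\|$. Correcting our section and letting $r\to\infty$ slowly, we obtain $s_N\in\mathcal H_N$ with $\|s_N\|\to\|F\|$ and $S_Ns_N\to F$.

Hence $\|\lambda\circ S_N\|\to\|\lambda\|_{\mathfrak F^*}$ for every finite linear combination $\lambda$ of point evaluations of derivatives. These norms are the standard deviations of $\lambda(V_{\nu_N})$ and $\lambda(G)$, so the covariances converge. By (a), $\mathbf E|V_\nu(\zeta)|^2\le Ce^{|\zeta|^2}$, and tightness follows from the Cauchy estimates. ∎

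We record two consequences, valid for $G$ and, uniformly for large $N$, for $V_\nu$.

- The supremum over a fixed ball has bounded moments of every order.
- A fixed number of jets of fixed order, at bounded and uniformly separated points, have a bounded joint density.

For the second, note that these functionals are independent on polynomials. A sequence of degenerating covariances would therefore contradict (b).

### 2.2. Regular fields

Fix an integer $\kappa\ge6$, and put

$$m=4\kappa+21,\qquad a=\frac1{100m^2},\qquad b=\frac1{8m},\qquad \mathbb B=\{|z|<2,\ |c|<1\}.$$

For a holomorphic map $F:\mathbb B\to\mathbb C^2$, regard $W=F(\cdot,0)$ as a vector field in the plane. Let $W^k\ell$ denote the $k$-th derivative of a function $\ell$ along $W$. We call $F$ *$t$-regular* if:

- **(R1)** $|F|\le t^a$ on $\mathbb B$;
- **(R2)** $|W|\ge t^{-b}$ on some sphere $|z|=r$ with $\frac12\le r\le1$;
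- **(R3)** $\max_{1\le k\le m}|W^k\ell(z)|\ge t^{-1/4}$ whenever $|z|\le1$, $|W(z)|\ge t^{-b}$, and $\ell$ is a linear form of norm one.

We call $F$ *nearly $t$-regular* if its uniform distance on $\mathbb B$ from some $t$-regular field is less than $1/t$. This is an open condition.

**LEMMA 2.2.** *The probability that $G$ is not $t$-regular is at most $Ct^{-\kappa}$. The same bound holds for $V_\nu$ when $|\nu|\le3T$ and $N$ is large.*

*Proof.* Markov's inequality handles (R1). We now assume (R1), with $t$ large.

Fix $j=\lceil2\kappa/b\rceil$ distinct radii in $[\frac12,1]$, and take a $t^{-a-b}$-net on each of the corresponding spheres. If (R2) fails, then $|W|\le Ct^{-b}$ at one point of each net. This has probability at most

$$Ct^{3(a+b)j}\,t^{-4bj}\le Ct^{-\kappa}.$$

Next take a $t^{-1/2}$-net of pairs $(z,\ell)$, with $O(t^4)$ elements. The functions $W^k\ell(z)$ are $Ct^{ma}$-Lipschitz in $(z,\ell)$. So if (R3) fails, some pair in the net satisfies

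$$|W(z)|\ge\tfrac12t^{-b},\qquad|W^k\ell(z)|\le2t^{-1/4}\quad(2\le k\le m).\tag{3}$$

For $k\ge2$,

$$W^k\ell=\ell\big(D^{k-1}W(W,\dots,W)\big)+\text{a function of the $(k-2)$-jet of }W.$$

The first term is a linear functional of the Taylor coefficients of degree $k-1$, and its norm is at least $C^{-1}|W|^{k-1}\ge C^{-1}t^{-1/8}$. The $k$-th condition in (3) therefore confines one complex coordinate of these coefficients to a disc of area $Ct^{-1/4}$.

The $(m-1)$-jet has at most $4m^2$ real coordinates, each $O(t^a)$, and it has bounded density. By Fubini's theorem, (3) has probability at most $Ct^{1-(m-1)/4}=Ct^{-\kappa-4}$. Summing over the net completes the proof. ∎

**LEMMA 2.3.** *Let $F$ be $t$-regular, with $t$ large, and let $z,\ell$ be as in* (R3). *There is no holomorphic function $u$ on the disc $|\tau|<t^{-4a}$ such that*

$$\operatorname{Re}u\ge\operatorname{Re}u(0)-10t^{-1/2},\qquad|u^{(k)}(0)-W^k\ell(z)|\le t^{-1/2}\quad(1\le k\le m).$$

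*Proof.* Carathéodory's inequality would give $|u^{(k)}(0)|\le20\,k!\,t^{-1/2+4ak}=o(t^{-1/4})$, contrary to (R3). ∎

### 2.3. Steering a leaf

Let $M$ be the closure of a leaf of $\mathcal F_s$. We work in the chart at $q$, with $N$ large, and penalize motion across the planes $c=\mathrm{const}$ by

$$\Psi(c)=\rho^{10}|c|^2.$$

Note that $\Psi(c)\le2T$ implies $|c|\le\rho^{-2}$.

**LEMMA 2.4.** *Suppose that $(z_0,c_0)\in M$, with $|z_0|\le3T$ and $\Psi(c_0)\le2T$. Let $|z_0-\nu|<r\le\rho$, and let $\ell$ be a linear form of norm at most one. Then there is a point $(z,c)\in M$ with*

$$|z-\nu|=r,\qquad\operatorname{Re}\ell(z-z_0)+\Psi(c)\le\Psi(c_0)+1/\rho.$$

*Proof.* For small $\delta>0$, maximize

$$-\operatorname{Re}\ell(z-z_0)-\Psi(c)+\rho^{-10}|z-\nu|^2+\delta\log|V|$$

over $M\cap\{|z-\nu|\le r,\ |c|\le1\}$. Comparison with nonsingular points of $M$ near $(z_0,c_0)$ shows that the maximum is at least $-\Psi(c_0)-o(1)$ as $\delta\to0$. So it is attained at a point with $V\ne0$ and $|c|<1$.

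On a leaf, (2) bounds the Levi form of $\Psi$ by $C\rho^{-20}|dz|^2$. Our function is therefore strictly subharmonic on leaves, and the maximum point must satisfy $|z-\nu|=r$. Since $\rho^{-10}r^2\le\rho^{-8}$, the inequality follows for small $\delta$. ∎

**PROPOSITION 2.5.** *There is a constant $t_0$ with the following property. Suppose that $M$ contains a point with $|\zeta|\le\rho^{-10}$. Let $o\in\mathbb C^2$, $|o|\le T$, and let $(z_*,c_*)$ minimize $|z-o|+\Psi(c)$ on $M\cap\{|\zeta|\le5T\}$. Then $\Psi(c_*)\le T+1$ and $|z_*|\le2T+1$.*

*Moreover, let $\nu$ be a site within $\frac14$ of $z_*$. If $V_\nu$ is nearly $t$-regular for some $t\in[t_0,\rho]$, then $|z_*-o|<t$.*

*Proof.* The minimum is at most $T+1$, which gives the first assertion.

Suppose that $|z_*-o|\ge t$, and let $F$ be a $t$-regular field within $1/t$ of $V_\nu$. Put $\ell=\langle\cdot,z_*-o\rangle/|z_*-o|$. For $|z-z_*|\le3$,

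$$|z-o|\le|z_*-o|+\operatorname{Re}\ell(z-z_*)+5/t.$$

By minimality,

$$\operatorname{Re}\ell(z-z_*)+\Psi(c)-\Psi(c_*)\ge-5/t\quad\text{on }M\cap(\nu+\mathbb B).\tag{4}$$

Apply Lemma 2.4 to the sphere about $\nu$ given by (R2). We obtain $(z',c')\in M$, with $z'$ on that sphere, at which the left side of (4) is at most $1/t$. In particular $|c'|\le\rho^{-2}$.

Let $(z(\tau),c(\tau))$ be the orbit through $(z',c')$ of the field $(V_\nu,\Gamma V_\nu)$, regarded as a field on $\nu+\mathbb B$. By (R1), the orbit exists and stays in $M\cap(\nu+\mathbb B)$ for $|\tau|<t^{-4a}$. Along it, $c$ changes by $O(\rho^{-15})$, so $\Psi$ changes by $O(\rho^{-7})$. Thus (4) shows that $u(\tau)=\ell(z(\tau))$ satisfies $\operatorname{Re}u\ge\operatorname{Re}u(0)-7/t$.

The derivative $u^{(k)}(0)$ is a polynomial of degree $k$ in the jet of the field. By the Cauchy estimates, replacing $\Gamma$ by $0$, $c'$ by $0$ and $V_\nu$ by $F$ changes it by $O(t^{ma-1})$. After these replacements it equals $W^k\ell(z'-\nu)$. This contradicts Lemma 2.3 if $t_0$ is large. ∎

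## 3. Contracting holonomy

### 3.1. Covering systems

Give $\mathbb C^n$ the maximum norm, with open balls $D_r$ and coordinates indexed by $0\le k\le n-1$. Suppose that $D_6$ is embedded in $X_s$ as a transversal to $\mathcal F_s$. A *covering system* is a family of holonomy maps of the form

$$f_\gamma(v)=v+\Delta\big(\gamma-v+e_\gamma(v)\big),\qquad\gamma\in\{\pm3,\pm3i\}^n.\tag{5}$$

Here $\Delta$ is diagonal with entries $0<\Delta_k\le\frac1{10}$, and $\|e_\gamma\|,\|De_\gamma\|\le\frac1{100}$ on $D_6$. We impose no relation among the $\Delta_k$.

**LEMMA 3.1.** *Suppose that $\mathcal F_s$ has a covering system.*

(a) *The closure of any leaf that meets $D_5$ contains $D_1$.*

(b) *If a measurable union of leaves meets $D_1$ in a set $Y$ of positive measure, then $Y$ contains a nonempty open set, up to a null set.*

*Proof.* By (5), each $f_\gamma$ is injective, maps $D_5$ into itself, and satisfies $\|Df_\gamma\|\le\theta:=1-0.99\min_k\Delta_k<1$. We claim that

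$$\overline{D_1}\subset\bigcup_\gamma f_\gamma(D_1).\tag{6}$$

Given $v\in\overline{D_1}$, choose $\gamma$ with $\operatorname{Re}(\gamma_k\bar v_k)\ge2|v_k|$ for all $k$. Then

$$|v_k-\Delta_k\gamma_k|^2\le|v_k|^2-4\Delta_k|v_k|+9\Delta_k^2\le(1-\tfrac32\Delta_k)^2,$$

where the last inequality holds by convexity in $|v_k|\in[0,1]$. Hence the map

$$v'\mapsto(I-\Delta)^{-1}\big(v-\Delta\gamma-\Delta e_\gamma(v')\big)$$

is a contraction of $\overline{D_1}$ into $D_1$. Its fixed point solves $f_\gamma(v')=v$, which proves (6).

By (6), any $v\in D_1$ is the image of a point of $D_1$ under a composition of $j$ of the maps $f_\gamma$. The same composition sends all of $D_5$ to within $6\theta^j$ of $v$. This proves (a).

For (b), choose nonnegative $\chi_\gamma\in C_c^\infty(f_\gamma(D_1))$ with sum $1$ on $\overline{D_1}$. For $\phi\in L^1(D_1)$, extended by zero, put

$$\mathcal L\phi=\sum_\gamma\big((\chi_\gamma\phi)\circ f_\gamma\big)\,|\det\nolimits_{\mathbb R}Df_\gamma|.$$

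This operator is positive and preserves integrals. It preserves $C_c^\infty(D_1)$, and also the class of functions vanishing outside $Y$. The chain rule gives

$$\|D^j\mathcal L\phi\|_1\le\theta^j\|D^j\phi\|_1+C_j\sum_{i<j}\|D^i\phi\|_1\qquad(j\ge1),$$

with constants depending on the system. Induction on $j$ and the Sobolev inequality yield

$$\limsup_{l\to\infty}\|\mathcal L^l\phi\|_{C^1}\le C'\|\phi\|_1\qquad(\phi\in C_c^\infty(D_1)).$$

Approximate $1_Y$ in $L^1$ by such functions. Since $\mathcal L$ does not increase the $L^1$ norm, a diagonal argument gives a subsequence of $\mathcal L^l1_Y$ converging in $L^1$ to a continuous function $\psi\ge0$. This function has positive integral and vanishes almost everywhere outside $Y$. The open set $\{\psi>0\}$ has the required property. ∎

### 3.2. A polynomial model

Translations and dilations of $x$, dilations of $y$, and addition to $y$ of a polynomial of degree at most $n$ all preserve the form of $E$. We may therefore assume that $p_0$ is the origin of the jet coordinates and that $A,B$ are orthonormal there. We choose the charts of §2 so that $Z_1=A$ and $Z_2=B$ at $p_0$.

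Suppose that $N\to\infty$, $q_N\to p_0$ and $|\nu_N|\le2T$. Recenter the jet coordinates at the point $\zeta=\nu_N$, by translating $x$ and subtracting from $y$ a polynomial of degree less than $n$. Then put

$$(\sigma,w,u_1,\dots,u_{n-1})=\sqrt N\,(x,y_{n-1},y_{n-2},\dots,y_0).$$

As functions of $\zeta-\nu_N$, these coordinates converge locally uniformly to a fixed linear coordinate system, which we denote by the same letters. In the limit, $\{u=0\}=\{c=0\}$, and $(\sigma,w)=(z_1,z_2)$ on this plane.

The leaves are the solutions of

$$\frac{dw}{d\sigma}=\frac PQ,\qquad\frac{du_1}{d\sigma}=\varepsilon w,\qquad\frac{du_k}{d\sigma}=\varepsilon u_{k-1}\quad(k\ge2),\tag{7}$$

where $(Q,P)=(I+o(1))V_{\nu_N}$ locally uniformly. Let $e_1=(1,0)$.

**LEMMA 3.2.** *There exist numbers $\sigma_*\ge1$ and $\eta>0$, a polynomial map $g:\mathbb C^{n+1}\to\mathbb C^2$, and a compact set $K\subset\{\operatorname{Re}z_1\ge1\}$ such that:*

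(a) *$|g-e_1|\le\frac1{20(\sigma_*+1)}$ on $K_0=\{z_1\in[-1,\sigma_*],\ |z_2|\le1,\ c=0\}$;*

(b) *$K$ is a neighborhood of $\{\sigma=\sigma_*,\ (w,u)\in\overline{D_7}\}$, and $|g_1|\ge3\eta$ on $K$;*

(c) *along any sequence as above, if a constant multiple of $V_{\nu_N}$ is within $2\eta$ of $g$ on $K$, then for large $N$ there is a covering system on $\{\sigma=\sigma_*\}$, in the coordinates $v=(w,u)$.*

*Proof.* Since $z_1-\sigma$ is linear in $u$, we can choose $\sigma_*\ge1$ so that $\operatorname{Re}z_1\ge2$ whenever $\operatorname{Re}\sigma\ge\sigma_*$ and all $|u_k|\le8$.

For each $\gamma$, take a simple loop $C_\gamma$ in $\{\operatorname{Re}\sigma\ge\sigma_*\}$, based at $\sigma_*$ and smooth elsewhere. We take these loops to be disjoint except at $\sigma_*$. Define moments

$$m_k(f)=\int_{C_\gamma}\frac{(\sigma_*-\sigma)^{k-1}}{(k-1)!}f(\sigma)\,d\sigma,\qquad1\le k\le n-1.$$

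If a solution of (7) is continued around $C_\gamma$, repeated integration gives the exact formula

$$u_k(\text{end})=u_k(\text{start})+\varepsilon^k\,m_k(w).\tag{8}$$

The moments are linearly independent on each subarc. So we can choose smooth functions along $C_\gamma$, constant near each end, as follows:

- $\phi$ is nowhere zero, goes from $1$ to $\frac9{10}$, and has moments as small as we please;
- $\psi_0$ goes from $0$ to $\gamma_0/10$, and $m_k(\psi_0)=\gamma_k$;
- for $1\le j\le n-1$, $\psi_j$ vanishes at both ends, and $m_k(\psi_j)=-\delta_{jk}$.

Put $\alpha=\phi'/\phi$ and $\beta_j=\psi_j'-\alpha\psi_j$. With $u$ held constant, the equation

$$\frac{dw}{d\sigma}=\alpha w+\beta_0+\sum_{j\ge1}\beta_ju_j\tag{9}$$

has the solutions $w=w_0\phi+\psi_0+\sum_{j\ge1} u_j\psi_j$. These satisfy

$$w(\text{end})=w_0+\tfrac1{10}(\gamma_0-w_0),\qquad m_k(w)=\gamma_k-u_k+w_0m_k(\phi).\tag{10}$$

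Extend $\alpha$ and the $\beta_j$ by zero to $[-1,\sigma_*]$. They become continuous functions on the compact set $\mathcal Y=[-1,\sigma_*]\cup\bigcup_\gamma C_\gamma$, which has area zero. By the Hartogs–Rosenthal theorem [Ga, Ch. II], they are uniform limits on $\mathcal Y$ of rational functions with poles off $\mathcal Y$. Replace them by close rational approximations. Then (10) holds up to arbitrarily small errors for $(w_0,u)\in D_7$.

Let $Q_0(\sigma)$ be a common denominator, with no zeros on $\mathcal Y$. After multiplying it by a suitable polynomial with no zeros on $\mathcal Y$, we may assume that $Q_0$ is as close to $1$ on $[-1,\sigma_*]$ as we wish. Define

$$g=Q_0(\sigma)\Big(1,\ \alpha w+\beta_0+\sum_{j\ge1}\beta_ju_j\Big).$$

Then (a) holds. Let $K$ be a small compact neighborhood of the trajectories of (9) along the loops with initial values in $\overline{D_7}$. Then (b) holds for small $\eta$.

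If $\eta$ is small and $N$ is large, the solutions of (7) along the loops are uniformly close to those of (9). By (8) and (10), their holonomy has the form (5), with

$$\Delta=\operatorname{diag}\big(\tfrac1{10},\varepsilon,\varepsilon^2,\dots,\varepsilon^{n-1}\big)$$

and with $e_\gamma$ as small as we please on $D_7$. The Cauchy estimates then bound $De_\gamma$ on $D_6$. ∎

*Remark:* The error in the $k$-th coordinate carries the factor $\varepsilon^k$, because (8) is exact. This is why a perturbation of fixed size does not destroy even the weakest of the contractions.

## 4. The limit foliation

For an entire map $V:\mathbb C^{n+1}\to\mathbb C^2$, let $W=V(\cdot,0)$. Put

$$\nu_R=(R,0)\in\mathbb C^2,\qquad S_R=\{z_1=R+\sigma_*,\ |z_2|<1\}.$$

Let $\mathcal V(R,r)$ be the set of $V$ such that:

- **(V1)** $|V_{\nu_R}-g|<\eta$ on $K$;
- **(V2)** $W$ has no zero on the sphere $|z|=r$, and every leaf of $W$ through this sphere meets $S_R$.

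By (V1) and Lemma 3.2(b), $W$ is transverse to $S_R$.

**PROPOSITION 4.1.** *There is an $R$ such that $\inf_{r>0}\mathbf P\big(G\in\mathcal V(R,r)\big)>0$.*

### 4.1. Preliminaries

Let $M\subset\mathbb C^2$ be the closure of a leaf of an entire vector field $W$, and let $\mathcal B$ be an open ball meeting $M$. Suppose that $\psi$ is continuous on $M\cap\overline{\mathcal B}$ and subharmonic on leaves. Then $\psi$ attains its maximum on $M\cap\partial\mathcal B$. To see this, maximize $\psi+\delta|z|^2+\delta\log|W|$ and let $\delta\to0$.

In particular $M$ is unbounded. Being connected, it meets every sphere about $0$ of radius at least $\operatorname{dist}(0,M)$.

**LEMMA 4.2.** *If $z_0\in M\cap\mathcal B$ and $\ell$ is a linear form, then there is a point $z'\in M\cap\partial\mathcal B$ with $\operatorname{Re}\ell(z')=\operatorname{Re}\ell(z_0)$.*

*Proof.* Among the points of $\ell(M\cap\overline{\mathcal B})$ with real part $\operatorname{Re}\ell(z_0)$, let $\lambda$ have the largest imaginary part. Apply the maximum principle to $1/|\ell-\lambda-i\delta|$. It shows that $\ell(M\cap\partial\mathcal B)$ comes within $\delta$ of $\lambda+i\delta$. Now let $\delta\to0$. ∎

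### 4.2. Proof of Proposition 4.1

Consider the following events:

- **(E1)** $|G(z,0)|\le R^ae^{|z|^2/2}$ for $|z|\le R$;
- **(E2)** $G_\nu$ is $|\nu|$-regular at every site with $|\nu|\ge R-1$;
- **(E3)** $|G_{\nu_R}-g|<\min\big(\frac\eta2,\frac1{20(\sigma_*+1)}\big)$ on $K\cup K_0$.

The probabilities of (E1) and (E2) tend to $1$ as $R\to\infty$, by the moment bounds and Lemma 2.2. The probability of (E3) is positive and independent of $R$. So for large $R$ the three events hold together with positive probability. Assume that they hold, and put

$$V=G+H,\qquad H(\zeta)=\Lambda Jz,\qquad\Lambda=R^{2a-1}e^{R^2/2},\qquad J=\begin{pmatrix}1&1/2\\0&1\end{pmatrix}.$$

We shall show that $V$ satisfies (V1) and that *every* leaf of $W$ meets $S_R$.

This suffices. Indeed, $H\in\mathfrak F$, so the laws of $G+H$ and $G$ are equivalent by the Cameron–Martin theorem [Bo]. Also, $G(\cdot,0)$ almost surely has no zero on a given sphere, since its values have bounded density in $\mathbb R^4$ and the sphere has dimension three.

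We have

$$H_{\nu_R}(\zeta)=R^{2a}e^{-Rz_1}\big(e_1+Jz/R\big).\tag{11}$$

This tends to zero on $K$, so (V1) holds for large $R$. Now let $M$ be the closure of a leaf of $W$, and put $d=\operatorname{dist}(0,M)$.

**Step 1: $d\le R$.** Suppose that $d>R$. Choose $z_0\in M$ with $|z_0|=d+d^{-1/2}$, and a site $\nu$ within $\frac14$ of $z_0$. Put $t=|\nu|$ and $\ell=\langle\cdot,z_0\rangle/|z_0|$. Since $|z|\ge d$ on $M$, we have

$$\operatorname{Re}\ell(z-z_0)\ge-2t^{-1/2}\qquad(z\in M,\ |z-z_0|\le3).\tag{12}$$

Apply Lemma 4.2 to the sphere about $\nu$ given by (R2) for $G_\nu$. We get a point $z'\in M$ on this sphere with $\operatorname{Re}\ell(z'-z_0)=0$. In particular $|z'|\ge|z_0|$.

On the ball of radius $\frac12d^{-1/2}$ about $z'$,

$$|H|e^{-|z|^2/2}\le Cd\,e^{-\sqrt d/2}.$$

So the $(m-1)$-jet of $H_\nu(\cdot,0)$ at $z'-\nu$ is $O(1/t)$.

On all of $M$ we have $|H|e^{-|z|^2/2}\le2R^{2a}$. Hence $|V_\nu|\le t^{3a}$ at the points of $M$ within distance $2$ of $\nu$. The orbit $z(\tau)$ of $V_\nu$ through $z'$ remains in $M$, so it exists and stays in that ball for $|\tau|<t^{-4a}$.

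By (12) and the bound on the jet, the function $u(\tau)=\ell(z(\tau))$ contradicts Lemma 2.3 for $F=G_\nu$.

**Step 2: $M$ meets the unit sphere.** For $1\le|z|\le R$ we have $\Lambda|z|e^{-|z|^2/2}\ge R^{2a}$ and $\operatorname{Re}\langle Jz,z\rangle\ge\frac34|z|^2$. By (E1), $\operatorname{Re}\langle W,z\rangle>0$ in this shell. The point of $M$ nearest to $0$ therefore cannot lie in the shell, since the backward flow would bring it closer. So $d\le1$, and $M$ contains a unit vector $v$.

**Step 3: $M$ passes within $2R^{-1/2}$ of $(R/4,0)$.** On $|z|\le R/2$, (E1) gives

$$|W/\Lambda-Jz|\le e^{-R^2/3}.\tag{13}$$

The linear orbit through $v$ is $e^{\tau J}v=e^\tau(p(\tau),v_2)$, where $p(\tau)=v_1+\tau v_2/2$.

Put $R'=R^{3/2}$. One of the two discs $|\tau\mp2iR'|<R'$ contains no zero of $p$. On the concentric closed disc of radius $R'/2$ we have $|p'/p|\le2/R'$. It follows that, on this smaller disc,

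$$|v_2|\le4|p|/R',\qquad\tfrac17\le|p|\le2R'.$$

For a suitable integer $j$, the map $\tau\mapsto\log(R/4)+2\pi ij-\log p(\tau)$ is therefore a contraction of the smaller disc into itself. Its fixed point $\tau_1$ satisfies $\operatorname{Re}\tau_1=O(\log R)$ and

$$e^{\tau_1}p(\tau_1)=R/4,\qquad|e^{\tau_1}v_2|\le R^{-1/2}.$$

Join $0$ to $\tau_1$ by the polygonal path through $-R$ and $-R+i\operatorname{Im}\tau_1$. On its first two segments the linear orbit has norm at most $1$. On the third its norm increases to at most $R/4+1$. The path has length $O(R^{3/2})$. By (13) and Gronwall's inequality, the orbit of $W/\Lambda$ differs from the linear orbit by at most $e^{CR^{3/2}-R^2/3}$ along the path. This proves the claim.

**Step 4: $M$ meets $S_R$.** Start from the point found in Step 3, and continue its leaf as a graph over $z_1$. Move $z_1$ first to $R/4$ and then along the real axis.

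Until $z_1=R-1$, and as long as $|z_2|\le1$, (E1) gives $|W/\Lambda-Jz|\le Re^{1-R}$. Therefore

$$|dz_2/dz_1|\le5\big(|z_2|+Re^{1-R}\big)/R,$$

and we reach $z_1=R-1$ with $z_2=O(R^{-1/2})$.

On the remaining segment we use coordinates centered at $\nu_R$, so that we are in $K_0$. There the factor $\mu=R^{2a}e^{-Rz_1}$ in (11) is real and positive. By (E3) and Lemma 3.2(a),

$$V_{\nu_R}=(1+\mu)(e_1+e),\qquad|e|\le\frac1{10(\sigma_*+1)}.$$

So $z_2$ changes by at most $\frac19$ on this segment, and we arrive in $S_R$.

Since $S_R$ is an open transversal, the leaf whose closure is $M$ also meets it. ∎

## 5. Density and ergodicity

Fix a $1/N$-net $\mathcal N\subset X$ with $O(N^{2n+2})$ points. Let $\Omega_1\subset\mathcal H_N$ be the set of sections for which $V_\nu$ is nearly $\rho$-regular in the chart at every $q\in\mathcal N$ and at every site $|\nu|\le3T$. This set is open, and Lemma 2.2 gives

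$$\mu_N(\Omega_1)\ge1-CN^{2n+3-\kappa/40}.\tag{14}$$

Every point of $X$ has dilated coordinates $O(\rho^{-20})$ in the chart at some $q\in\mathcal N$. So Proposition 2.5 applies starting from any point of a leaf closure.

### 5.1. Reaching a neighborhood of $p_0$

**LEMMA 5.1.** *Let $U\subset X$ be open and nonempty. For large $N$ and $s\in\Omega_1$, every leaf of $\mathcal F_s$ meets $U$.*

*Proof.* Otherwise there are leaf closures $M_N$, with $N\to\infty$, converging in the Hausdorff metric to a nonempty compact set $M_\infty$ disjoint from $U$.

Let $p\in M_N$ and $e\in E_p$, with $|e|\le1$. Proposition 2.5, with $t=\rho$, gives a point of $M_N$ within $O(\varepsilon\rho)$ of $\exp_p(\varepsilon Te)$. The error $\varepsilon\rho$ is negligible compared with the step $\varepsilon T$. By the convergence of Euler's method, $M_\infty$ is invariant under the flow of every smooth real vector field tangent to $E$.

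The Chow–Rashevskii theorem [Mo, Ch. 2] says that any two points of a connected manifold are joined by finitely many such flows when the distribution is bracket generating. Hence $M_\infty=X$, a contradiction. ∎

### 5.2. Reaching a covering system

**LEMMA 5.2.** *There are a neighborhood $U_0$ of $p_0$ and a number $\delta_0>0$ with the following property. For large $N$, each $q\in\mathcal N\cap U_0$ and each site $|o|\le T$, there is a Borel set $\mathcal G_{q,o}\subset\mathcal H_N$ of measure at least $\delta_0$ for which the following holds.*

*Suppose that $s\in\Omega_1$, $s'\in\mathcal G_{q,o}$, and that their local representatives satisfy*

$$|V-V'|\,e^{-|\zeta|^2/2}\le\rho^{-5/4}\quad\text{on }|\zeta-o|\le2\rho.\tag{15}$$

*Then $\mathcal F_s$ has a covering system whose polydisc $D_5$ meets every leaf that has a point with $|\zeta|\le\rho^{-10}$.*

*Proof.* Take $R$ from Proposition 4.1, and let $\delta>0$ be the infimum there. Choose $r\ge t_0+2$ so large that the sum of the bounds $C(|\nu|-1)^{-\kappa}$ from Lemma 2.2, over the sites $|\nu|\ge r-1$, is at most $\delta/8$. By inner regularity, there is a compact set $\mathcal C\subset\mathcal V(R,r)$ with $\mathbf P(G\in\mathcal C)\ge\delta/2$.

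We claim that there is an integer $j$ with the following property. Suppose that $N\ge j$, that $\operatorname{dist}(q,p_0)\le1/j$, and that $V_o$ is within $1/j$ of an element of $\mathcal C$ on $|\zeta|\le j$. Then:

- there is a covering system on the transversal $\sigma=\sigma_*$, in the jet coordinates centered at $o+\nu_R$;
- every point with $|z-o|=r$ and $|c|\le\rho^{-2}$ lies on a leaf that meets $D_5$.

If not, take a sequence of counterexamples. After passing to a subsequence, $V_o$ converges locally uniformly to some $V^\infty\in\mathcal C$. By (V1) and Lemma 3.2(c), the covering systems exist for large $N$. We may also assume that the offending points, translated by $-o$, converge to a point $(z,0)$ with $|z|=r$. By (V2), a compact path in a leaf of $(V^\infty,0)$ joins this point to $S_R$, where the leaf crosses the transversal. Since $\Gamma\to0$, the nearby leaves of $\mathcal F_s$ follow this path and meet $D_5$. This contradiction proves the claim.

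Let $U_0$ be the ball of radius $1/j$ about $p_0$. Define $\mathcal G_{q,o}$ by the two conditions:

- $V'_o$ is at distance less than $1/(2j)$ from $\mathcal C$ on $|\zeta|\le j$;
- $V'_{o+\nu}$ is $(|\nu|-1)$-regular for all sites with $r-1\le|\nu|\le\rho+1$.

The first condition describes an open neighborhood of $\mathcal C$. By Lemma 2.1(b), it has probability at least $\delta/4$ for large $N$, uniformly in $q$ and $o$. So we may take $\delta_0=\delta/8$.

Now assume (15). Then the claim applies to $s$, and $V_{o+\nu}$ is nearly $(|\nu|-1)$-regular at the sites listed above. Let $M$ be the closure of a leaf as in the statement, and take $(z_*,c_*)$ from Proposition 2.5.

Since $s\in\Omega_1$, we have $|z_*-o|<\rho$. If $|z_*-o|\ge r$, choose a site $o+\nu$ within $\frac14$ of $z_*$. Proposition 2.5 then gives $|z_*-o|<|\nu|-1$, which is absurd. So $|z_*-o|<r$.

Lemma 2.4, with $\ell=0$, now gives a point of $M$ with $|z-o|=r$ and $|c|\le\rho^{-2}$. By the claim, $M$ meets the open transversal $D_5$. Hence so does the leaf itself. ∎

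Fix $q\in\mathcal N\cap U_0$, and consider the sites

$$o_i=(8i\lceil\rho\rceil,0),\qquad0\le i<I=\lfloor\rho^4/16\rfloor.$$

The balls of radius $2\rho+1$ about them are disjoint. Let $\mathcal A_q$ be the set of sections that belong to at least $\delta_0I/2$ of the sets $\mathcal G_{q,o_i}$. The expected number of such memberships is at least $\delta_0I$, so $\mu_N(\mathcal A_q)\ge\delta_0/2$. No independence is needed here.

Gaussian concentration [Bo], applied to the $1$-Lipschitz function $\operatorname{dist}(\cdot,\mathcal A_q)$, gives

$$\mu_N\{\operatorname{dist}(s,\mathcal A_q)\ge\rho^{1/2}\}\le Ce^{-\rho/C}.\tag{16}$$

Suppose that $\|s-s'\|<\rho^{1/2}$ with $s'\in\mathcal A_q$. Among the indices $i$ with $s'\in\mathcal G_{q,o_i}$, there is one for which the squared $L^2$ norm of $s-s'$ on the corresponding ball is at most $2\rho/(\delta_0I)\le C\rho^{-3}$. By Lemma 2.1(a), condition (15) holds at $o_i$.

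Let $\Omega_2$ be the open set of sections with $\operatorname{dist}(s,\mathcal A_q)<\rho^{1/2}$ for all $q\in\mathcal N\cap U_0$. Apply Lemma 5.1 to a smaller neighborhood of $p_0$, and then Lemma 5.2. We conclude that for large $N$ and $s\in\Omega_1\cap\Omega_2$,

$$\textit{every leaf meets the polydisc $D_5$ of some covering system.}\tag{17}$$

### 5.3. Proof of the Main Theorem

Let $s\in\Omega_1\cap\Omega_2$. By (17) and Lemma 3.1(a), the closure of each leaf contains a transversal polydisc. It therefore has nonempty interior in $X$.

Let $M$ be a leaf closure. Its boundary $\partial M$ is closed, nowhere dense and invariant. If $\partial M$ met $X_s$, it would contain a leaf closure and so have interior points. Thus $M\cap X_s$ is open and closed in the connected manifold $X_s$, and $M=X$. This proves the first assertion.

For ergodicity, fix one covering system. Every leaf meets its polydisc $D_1$. Hence $X_s$ is covered by countably many flow boxes whose transversals map into $D_1$ by holonomy.

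Suppose that a measurable union of leaves and its complement both have positive measure. Then so do their intersections with $D_1$. By Lemma 3.1(b), these intersections contain nonempty open sets $O$ and $O'$, up to null sets. Since leaves are dense, a holonomy map takes a nonempty open subset of $O$ into $O'$. This is impossible, because holonomy preserves both sets and preserves null sets.

Finally, let $\mathcal O_N$ be the interior of the set of sections that satisfy both assertions and whose zero set has codimension two. For large $N$ the last condition holds on a nonempty Zariski open set, since $E\otimes L^N$ is globally generated. Thus $\mathcal O_N$ contains $\Omega_1\cap\Omega_2$ up to a null set. The set $\mathcal O_N$ does not depend on $\kappa$, and $\kappa$ can be taken arbitrarily large. So (14) and (16) give the stated bound on its measure. ∎

### 5.4. Proof of the Corollary

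The jets of $y$ lie in a leaf $\mathcal S$, away from the zeros of $Q$. The points of $\mathcal S$ that are outside $\mathbb C^{n+1}$ or satisfy $Q=0$ form a closed discrete subset of this Riemann surface. Their complement is connected, and $x$ is a local coordinate on it. Each point of the complement is therefore the jet of an analytic continuation of $y$.

The polynomial $Q$ does not vanish identically on the hyperplane $\{x=x_1\}$. Otherwise, since the zero set of $s$ has codimension two, that hyperplane would contain an open piece of a leaf, and this leaf would not be dense.

So the hyperplane is transverse to the foliation on the dense open subset where $Q\ne0$. The dense leaf $\mathcal S$ meets this subset in a dense set. ∎
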